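\documentclass[11pt]{article}
\usepackage{fullpage,parskip,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\LOG}{\mathsf{L}}
\newcommand{\NL}{\mathsf{NL}}

\title{Recognizing Perfect Graphs and Finding Odd and Even Holes\\
in Logarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{hole} of an $n$-vertex graph $G$ is an induced cycle with at least
four edges. By the Strong Perfect Graph Theorem, $G$ is perfect exactly when
neither $G$ nor its complement has a hole of odd length. Perfect graphs,
odd-hole-free graphs, and even-hole-free graphs can all be recognized in
polynomial time. The algorithms rely on distances or on recursive
decompositions, and computing distances is $\NL$-hard. We determine the space
complexity of all three problems.
\begin{enumerate}
\item An odd hole of $G$, if there is one, can be found deterministically in
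$O(\log n)$ space. Hence perfect graphs can be recognized in $O(\log n)$ space.
\item An even hole of $G$, if there is one, can be found deterministically in
$O(\log n)$ space.
\item The three recognition problems are complete for $\LOG$.
\end{enumerate}
A single algorithm handles both parities. It guesses $O(1)$ vertices and
computes $O(1)$ paths that are minimal in a lexicographic order. It needs no
decomposition theorem and no separate test for pyramids.
\end{abstract}

\section{Introduction}

Let $G$ be a simple undirected graph with $n$ vertices. A \emph{hole} of $G$ is
an induced cycle of length at least four. It is \emph{odd} or \emph{even}
according to its length. The graph $G$ is \emph{perfect} if chromatic number and
clique number agree on all of its induced subgraphs. Chudnovsky, Robertson,
Seymour, and Thomas~\cite{CRST} proved that $G$ is perfect if and only if
neither $G$ nor its complement has an odd hole. Chudnovsky, Cornu\'ejols, Liu,
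Seymour, and Vu\v{s}kovi\'c~\cite{CCLSV} tested this condition in $O(n^9)$ time.
Fifteen years later, Chudnovsky, Scott, Seymour, and Spirkl~\cite{CSSS} detected
odd holes alone within the same bound. The time for both tasks was then lowered
to $O(n^8)$~\cite{LLT} and $O(n^7)$~\cite{CLL}. Both parities are close to
intractability: deciding whether an odd hole, or an even hole, passes through a
given vertex is NP-complete~\cite{Bienstock}.

Much less is known about the memory that these tasks require. Write $\LOG$ and
$\NL$ for deterministic and nondeterministic logarithmic space. Reingold's
theorem~\cite{Reingold} puts undirected reachability in $\LOG$. With the work of
Reif~\cite{Reif}, it does the same for the recognition of several classical
subclasses of perfect graphs, such as chordal, comparability, and interval
graphs. For perfect graphs in general there is an obstacle. The algorithms above
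assemble a hole from shortest paths, and deciding distances is $\NL$-complete
even in undirected graphs~\cite{Tantau}. Implementing them as stated therefore
gives at best an $\NL$ bound, and so $O(\log^2 n)$ deterministic space by
Savitch's theorem. To our knowledge, whether perfect graphs can be recognized in
$\LOG$ has been open. We show that they can.

\begin{theorem}\label{thm:odd}
Given an $n$-vertex graph $G$, a deterministic algorithm using $O(\log n)$ space
can
\begin{enumerate}
\item[(1)] output an odd hole of $G$ or report that there is none, and hence
\item[(2)] decide whether $G$ is perfect.
\end{enumerate}
\end{theorem}

Even holes were first detected in polynomial time by Conforti, Cornu\'ejols,
Kapoor, and Vu\v{s}kovi\'c~\cite{CCKV}. Later algorithms take
$O(n^{31})$~\cite{CKS}, $O(n^{11})$~\cite{CL}, and $O(n^9)$~\cite{LLT} time. The
algorithm of~\cite{CKS} uses shortest paths, and the others decompose the graph
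recursively. Neither ingredient is needed.

\begin{theorem}\label{thm:even}
Given an $n$-vertex graph $G$, a deterministic algorithm using $O(\log n)$ space
can output an even hole of $G$ or report that there is none.
\end{theorem}

An easy matching lower bound completes the classification.

\begin{theorem}\label{thm:complete}
Recognizing perfect graphs, odd-hole-free graphs, and even-hole-free graphs are
each $\LOG$-complete under $\mathsf{NC}^1$ reductions.
\end{theorem}

\subsection{Technical overview and related work}

\textbf{Replacing shortest paths\quad}
We give the $i$-th vertex weight $2^i$. Lightest paths under these weights can
be computed from reachability queries alone. We analyze the lightest hole $C$ of
the desired parity. These weights also have a combinatorial advantage: skipping
one heavy vertex of $C$ pays for any number of lighter vertices. So every
shortcut of $C$ changes its parity, and two independent shortcuts cannot
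coexist. Moreover, the parts of $C$ to which a lightest shortcut attaches are
themselves lightest paths. We can therefore compute them and delete the whole
neighborhood of the shortcut without harming $C$. A constant number of such
deletions suffices.

\textbf{Cleaning\quad}
Shortcuts consisting of one vertex, which we call major, need a separate
argument. Removing such vertices by guesses is the cleaning technique of
Conforti and Rao~\cite{CR}. We do not compute a graph free of major vertices
once and for all. Instead, we show how to recover each path that we need
\emph{as if} they were absent (Lemma~\ref{lem:oracle}).

\textbf{Related work\quad}
The general plan of guessing a few vertices and joining them by optimal paths is
that of~\cite{CCLSV,CKS}. Lemma~\ref{lem:oracle} adapts the longest-gap idea
of~\cite[\S4]{CSSS}, in which a path avoiding the neighbors of one major vertex
is used to delete the others. Section~\ref{sec:oddguard} proves an analogue of
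the heavy-edge theorem of~\cite[\S3]{CSSS}, which concerns shortest holes and
does not apply to $C$. Its inclusion--exclusion step follows Chiu, Lai, and
Lu~\cite[Lemma~2.9]{CLL}. Closing two paths of different parities by a common
third path is the idea behind the jewels of~\cite{CCLSV} and the spades
of~\cite{CLL}. For other logspace algorithms on subclasses of perfect graphs,
see~\cite{KKLV}. Apart from~\cite{Reingold}, Ramsey's theorem, the use
of~\cite{CRST} for Theorem~\ref{thm:odd}(2), and the use of~\cite{CM} for
Theorem~\ref{thm:complete}, our proofs are self-contained.

\subsection{Preliminaries and roadmap}

Let $V(G)=\{1,\dots,n\}$. We identify an induced subgraph with its vertex set.
Let $N[X]$ consist of $X$ and all vertices with a neighbor in $X$. Sets $X$ and
$Y$ are \emph{anticomplete} if $N[X]\cap Y=\varnothing$. For a path $R$, let
$\|R\|$ be its number of edges and $R[u,v]$ its subpath from $u$ to $v$. All
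congruences are modulo~$2$.

The \emph{weight} of $X\subseteq V(G)$ is $\sum_{v\in X}2^v$. Thus $X$ is
lighter than $Y\ne X$ exactly when the heaviest vertex of their symmetric
difference lies in $Y$. A lightest $uv$-path of $G[U]$ is induced and unique,
and its subpaths are lightest paths of $G[U]$ between their ends. Let $L(U,u,v)$
be its vertex set, or $\varnothing$ if there is no such path.

A \emph{term} is an expression built from the sets $V(G)$, $\{v\}$, and
$\{1,\dots,v-1\}$ by the operations $X\cup Y$, $X\setminus Y$, $N[X]$, and
$L(X,u,v)$. Its \emph{size} is its number of symbols, where a vertex counts as
one symbol. A set is \emph{definable} if it is the value of a term of size
$O(1)$. All hidden constants are absolute. Sets of $O(1)$ vertices are
definable, and $O(1)$ operations on definable sets give a definable set.

Section~\ref{sec:main} reduces the three theorems to two structural lemmas.
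Sections~\ref{sec:odd} and~\ref{sec:even} prove these lemmas for odd and even
holes, respectively. Section~\ref{sec:end} lists some remaining questions.

\section{Finding a hole via lightest paths}\label{sec:main}

\begin{lemma}\label{lem:space}
For each constant $c$, membership of a vertex in the value of a term of size at
most $c$ can be decided in $O(\log n)$ space.
\end{lemma}

\begin{lemma}\label{lem:definable}
If $G$ has a hole of a given parity, then it has a definable hole of that
parity.
\end{lemma}

We derive the theorems from these lemmas, which are then proved in
\S\ref{sec:space} and \S\ref{sec:definable}.

\begin{proof}[Proof of Theorems~\ref{thm:odd} and~\ref{thm:even}]
Let $c$ bound the size of the term in Lemma~\ref{lem:definable}. A term of size
at most $c$ occupies $O(\log n)$ bits, so we can enumerate all of them. For each
one, test whether its value induces a connected $2$-regular graph whose order is
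at least four and has the desired parity. This takes $O(\log n)$ space by
Lemma~\ref{lem:space} and~\cite{Reingold}. Output the first value that passes
the test. By Lemma~\ref{lem:definable}, none passes only if no such hole exists.
Theorem~\ref{thm:odd}(2) follows from~\cite{CRST} by running the algorithm on
$G$ and on its complement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
It remains to prove hardness. Deciding whether distinct vertices $s$ and $t$ of
an undirected forest are connected is $\LOG$-complete under $\mathsf{NC}^1$
reductions~\cite{CM}. Replace every edge by a path of length four, and join $s$
and $t$ by a new path of length $j\in\{1,2\}$. If $s$ and $t$ were not
connected, the result is a forest, which is perfect and has no hole. Otherwise
it has exactly one cycle, which is a hole with the parity of $j$. Finally,
$\LOG$ is closed under complement.
\end{proof}

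\subsection{Proving Lemma~\ref{lem:space}}\label{sec:space}

\begin{proof}[Proof of Lemma~\ref{lem:space}]
Logspace computations are closed under a constant number of compositions, so it
suffices to list $R=L(U,u,v)$ given $U$, $u$, and $v$. We first test whether $R$
exists. For distinct nonadjacent vertices $y,z$ of $R$, let $\mu(y,z)$ be the
least $w$ such that $G[U]$ has a $yz$-path with interior in $\{1,\dots,w\}$. It
is computable in $O(\log n)$ space by~\cite{Reingold}. Since $R[y,z]$ is a
lightest path, $\mu(y,z)$ is its heaviest interior vertex.

To find the successor on $R$ of a vertex $y\ne v$, start with $z=v$ and replace
$z$ by $\mu(y,z)$ until $z$ is adjacent to $y$. Each step moves $z$ along $R$
toward $y$. As $R$ is induced, the last value is the successor of $y$. Only $y$
and $z$ have to be stored.
\end{proof}

\subsection{Proving Lemma~\ref{lem:definable}}\label{sec:definable}

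The following notation is used in the rest of the paper. Let $C$ be the lightest
hole of the given parity. Let $h$ be its heaviest vertex, with neighbors $s$ and
$t$ on $C$, and let $P=C-h$. Let $H$ be induced by the vertices lighter than $h$
that are nonadjacent to $h$, together with $s$ and $t$. Then $H$ is definable
and contains $P$. The choice of $C$ gives two facts.
\begin{itemize}
\item[F1:] No hole of $H$ has the parity of $C$.
\item[F2:] No induced $st$-path of $H$ that is lighter than $P$ has the parity
of $P$.
\end{itemize}
From now on, a vertex of $P$ is named by its position $0,\dots,m$ along $P$.
Arithmetic, inequalities, and the words left and right refer to positions.
Weights are compared only by the words lighter and heavier.

Let $D\subseteq V(H)\setminus V(P)$. The \emph{attachments} of $D$ are the
vertices of $P$ with a neighbor in $D$. Let $f(D)$ and $\ell(D)$ be the first
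and last of them, and call $P[f(D),\ell(D)]$ the \emph{span} of $D$. A
\emph{peak} of $D$ is an interior vertex of the span that is heavier than every
vertex of $D$. A \emph{shortcut} is a connected set $D$ with a peak. A vertex
$x$ is \emph{major} if $\{x\}$ is a shortcut. Let $M$ be the set of major
vertices.

A \emph{bridge} is either a major vertex or a shortcut inducing a path with
distinct ends $x$ and $z$, such that $x$ and $z$ are its only vertices with
attachments and $\ell(x)<f(z)$. Every attachment of a bridge $\beta$ has exactly
one neighbor in $\beta$. For distinct attachments $p$ and $q$, let $\beta(p,q)$
be the unique $pq$-path with nonempty interior in $\beta$. Let $w(\beta)$ be the
heaviest peak of $\beta$. Replacing the span of $\beta$ by
$\beta(f(\beta),\ell(\beta))$ turns $P$ into a lighter induced $st$-path. So F2
gives
\begin{equation}\label{eq:flip}
\|\beta(f(\beta),\ell(\beta))\|\equiv \ell(\beta)-f(\beta)+1.
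\end{equation}

Let $\beta$ and $\gamma$ be anticomplete bridges. A \emph{route} for them is a
minimal subpath of $P$ containing an attachment of each. It is either a common
attachment, or a path with one end attached only to $\beta$, the other end
attached only to $\gamma$, and no attachment in its interior. Distinct routes
have distinct left ends. Two anticomplete routes, joined through $\beta$ and
through $\gamma$, form a hole of $H$. The bridges are \emph{apart} if all their
routes have length at least two.

Suppose that $f(\beta)<f(\gamma)$ and $\ell(\beta)<\ell(\gamma)$. A route $r$ is
\emph{usable} if it lies in $P[f(\beta)+2,\ell(\gamma)-2]$. If its ends $p$ and
$q$ are attached to $\beta$ and $\gamma$, respectively, then
\[
Q(r)=P[0,f(\beta)]\cup\beta(f(\beta),p)\cup r\cup\gamma(q,\ell(\gamma))
\cup P[\ell(\gamma),m]
\]
is an induced $st$-path. It is lighter than $P$ unless $r$ contains the heavier
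of $w(\beta)$ and $w(\gamma)$. In particular, \emph{the spans of anticomplete
bridges intersect}. Indeed, if $\ell(\beta)<f(\gamma)$, then
$r=P[\ell(\beta),f(\gamma)]$ is usable and contains no peak, and $Q(r)$ has the
parity of $P$ by~\eqref{eq:flip}. This contradicts F2.

If $\beta$ and $\gamma$ have no common attachment, their attachments split from
left to right into maximal \emph{blocks} $B_0,\dots,B_k$, which belong
alternately to the two bridges. The routes are $r_1,\dots,r_k$, where $r_i$
joins $B_{i-1}$ to $B_i$. Since the spans intersect, $k\ge2$.

Finally, let $K$ map nonempty sequences of major vertices to subsets of $V(P)$.
A sequence $x_1,\dots,x_j$ of major vertices \emph{survives} $K$ if
\[
x_{i'}\notin N[x_i]\cup N[K(x_1,\dots,x_i)]\qquad\text{whenever } i<i'\le j.
\]
The next two lemmas are the only places where the parity of $C$ matters.

\begin{lemma}\label{lem:few}
No $17$ bridges are pairwise anticomplete and apart.
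\end{lemma}

\begin{lemma}\label{lem:guard}
For each $v\in V(P)$ there is a map $K$, with values in $V(P)\setminus\{v\}$,
such that every sequence surviving $K$ has $O(1)$ members and is mapped to a set
of $O(1)$ vertices.
\end{lemma}

\begin{lemma}\label{lem:oracle}
Let $U\subseteq V(H)$ be definable, and let $R$ be a lightest path between its
ends in $G[U\setminus M]$. If every vertex of $P$, with at most one exception,
has at most two neighbors on $R$, then $R$ is definable.
\end{lemma}

We now obtain Lemma~\ref{lem:definable} from Lemmas~\ref{lem:few}
and~\ref{lem:oracle}. Lemma~\ref{lem:oracle} is reduced to
Lemma~\ref{lem:guard} in \S\ref{sec:oracle}.

\begin{proof}[Proof of Lemma~\ref{lem:definable}]
We proceed in rounds, keeping a definable set $U$ with
$V(P)\subseteq U\subseteq V(H)$. Initially $U=V(H)$. Let $W=U\setminus M$.

Consider a walk in $G[W]$ from the left of a vertex $w$ of $P$ to its right.
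Suppose that the walk avoids $w$ and that its vertices outside $P$ are lighter
than $w$. Two successive visits of the walk to $P$ lie on opposite sides of $w$.
The vertices between these visits form a shortcut with peak $w$.

Now let $J$ be a subpath of $P$, and suppose that $G[W]$ has a lighter path with
the same ends. The heaviest vertex $w$ in the symmetric difference of the two
paths is interior to $J$, and the preceding remark applies. Therefore
\begin{quote}
$(*)$ $J$ is a lightest path of $G[W]$ unless $W$ contains a shortcut with a
peak in the interior of $J$.
\end{quote}
If $W$ contains no shortcut, then $P$ is definable by $(*)$ and
Lemma~\ref{lem:oracle}, and so is $C$. Otherwise let $D$ be the lightest
shortcut in $W$. Let $\tau$ be its heaviest vertex, $a=f(D)$, and $b=\ell(D)$.
We establish three statements.

\emph{S1: A subpath of $P$ with no interior vertex heavier than $\tau$ is
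definable.} A shortcut with a peak in its interior would be lighter than $D$. So
$(*)$ and Lemma~\ref{lem:oracle} apply.

\emph{S2: $D$ induces a path with distinct ends $x$ and $z$. For every peak $w$
of $D$, only $x$ has attachments left of $w$, and only $z$ has attachments right
of $w$.} Take a shortest path in $D$ from a vertex with an attachment left of
$w$ to a vertex with an attachment right of $w$. It is a shortcut, so it
contains all of $D$. Its ends are distinct because $D\cap M=\varnothing$. They
are the neighbors of $a$ and $b$ in $D$, so they do not depend on $w$.

\emph{S3: $D$ is definable.} Let $w$ be a peak of $D$. A lighter $xz$-path in
$G[W]$ has no vertex heavier than $\tau$. Adding $a$ and $b$ to it gives a walk
as in the remark above. So it contains a shortcut lighter than $D$, which is
impossible. Hence $D$ is a lightest path of $G[W]$. By S2, each vertex of $P-w$
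has at most one neighbor in $D$, and Lemma~\ref{lem:oracle} applies.

Case 1: $D$ has exactly one peak $w$. By S1, $P[a,w]$ and $P[w,b]$ are
definable. By S2 and S3, $Q=D\cup\{a,b\}$ is a definable induced $ab$-path.
Replacing $P[a,b]$ by $Q$ gives an induced $st$-path lighter than $P$. By F2,
$Q$ and $P[a,b]$ have different parities. Let
\[
S=L\bigl(\,(V(G)\setminus N[D\cup P[a+1,b-1]])\cup\{a,b\},\ a,\ b\,\bigr).
\]
This path exists, because the $ab$-path of $C$ through $h$ is a candidate. Both
$S\cup Q$ and $S\cup P[a,b]$ are definable holes, and their parities differ. One
of them proves the lemma.

Case 2: $D$ has two peaks $w<w'$. By S2, $\ell(x)\le w<w'\le f(z)$, and no
interior vertex of $D$ has an attachment. So $D$ is a bridge. Neither $x$ nor
$z$ is major, so their spans are definable by S1. Let $X$ consist of the
vertices of $P$ that lie in or next to these two spans. The set
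$N[D\cup X]\cap V(P)$ consists of $X$ and at most four more vertices. Hence
\[
U\setminus\bigl(N[D\cup X]\setminus V(P)\bigr)
\]
is definable, and we use it as $U$ in the next round. Every bridge found later
is anticomplete to $D$ and apart from $D$. By Lemma~\ref{lem:few}, Case~2 occurs
at most $16$ times. Thus all terms constructed have size $O(1)$.
\end{proof}

\subsubsection{Proving Lemma~\ref{lem:oracle}}\label{sec:oracle}

\begin{proof}[Proof of Lemma~\ref{lem:oracle}]
Let $v$ be the exceptional vertex of $P$, or any vertex of $P$ if there is none.
Take $K$ from Lemma~\ref{lem:guard}. A surviving sequence \emph{covers} $U$ if
it still survives when any one vertex of $U\cap M$ is appended. The empty
sequence covers every set. We prove the lemma for all pairs $(U,R)$ with this
choice of $v$, by downward induction on the length of a sequence covering $U$.
The induction has depth $O(1)$.

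Let $R$ run from $y$ to $z$. If $U\cap M=\varnothing$, then $R=L(U,y,z)$. This
includes the base case. Otherwise choose $x\in U\cap M$ as follows. If possible,
let $x$ have no neighbor on $R$. If not, let the first neighbor $r$ of $x$ along
$R$ be as late as possible.

Append $x$ to the sequence, and let $K'$ be the value of $K$ on the result. Let
$Z$ consist of $N[K']\cap V(R)$ and, if it is defined, $r$. Since $v\notin K'$,
we have $|Z|\le3|K'|+1$. So
\[
U'=U\setminus\bigl((N[x]\cup N[K'])\setminus Z\bigr)
\]
is definable. Since $Z\cap M=\varnothing$, the longer sequence covers $U'$.

If $x$ has no neighbor on $R$, then $R\subseteq U'$, and $R$ is definable by
induction. Otherwise $R'=R[y,r]$ lies in $U'$, so $R'$ is definable by
induction. We may assume $r\ne z$. Let $r^+$ be the successor of $r$ on $R$. By
the choice of $x$, every vertex of $U\cap M$ has a neighbor on $R'$. Hence
\[
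U''=(U\setminus N[R'])\cup\{r,r^+\}
\]
is disjoint from $M$. It contains $R[r,z]$ because $R$ is induced. Therefore
$R=R'\cup L(U'',r,z)$.
\end{proof}

\section{Odd holes}\label{sec:odd}

This section proves Lemmas~\ref{lem:few} and~\ref{lem:guard} when $C$ is odd. By
F1, all holes of $H$ are even.

For a bridge $\beta$, a \emph{$\beta$-edge} is an edge of $P$ whose ends have a
common neighbor in $\beta$. For $p\in V(P)$, let $\varphi_\beta(p)$ be the
number of $\beta$-edges in $P[0,p]$, modulo~$2$. Distinct attachments $p$ and
$q$ satisfy
\begin{equation}\label{eq:oddlen}
\|\beta(p,q)\|\equiv p+q+\varphi_\beta(p)+\varphi_\beta(q).
\end{equation}
To see this, note that the parity of the left side depends only on whether $p$
and $q$ attach to the same end of $\beta$. So both sides are additive, and we
may assume that $p$ and $q$ are consecutive attachments. Then either $pq$ is a
$\beta$-edge, or $\beta(p,q)\cup P[p,q]$ is an even hole. Both cases
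give~\eqref{eq:oddlen}. By~\eqref{eq:flip} and~\eqref{eq:oddlen}, the total
number of $\beta$-edges is odd.

Let $\beta$ and $\gamma$ be anticomplete bridges. A route $r$ contains no
$\beta$-edge or $\gamma$-edge, so $\varphi_\beta+\varphi_\gamma$ has a constant
value $\sigma(r)\in\{0,1\}$ on $r$. By~\eqref{eq:oddlen}, the hole formed by
anticomplete routes $r$ and $r'$ has parity $\sigma(r)+\sigma(r')$. Also,
$\|Q(r)\|\equiv m+\sigma(r)+1$ for a usable route $r$. Thus F1 and F2 give the
following.
\begin{itemize}
\item[O1:] Anticomplete routes have the same value of $\sigma$.
\item[O2:] A usable route $r$ with $\sigma(r)=1$ contains the heavier of
$w(\beta)$ and $w(\gamma)$.
\end{itemize}
Let $\alpha(\beta)=\varphi_\beta(w(\beta))$.

\begin{lemma}\label{lem:common}
Anticomplete bridges $\beta$ and $\gamma$ with $\alpha(\beta)=\alpha(\gamma)$
have a common attachment.
\end{lemma}

Among any three bridges, two have the same value of $\alpha$. So
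Lemma~\ref{lem:common} implies Lemma~\ref{lem:few}. We prove
Lemma~\ref{lem:common} in \S\ref{sec:common} and use it for
Lemma~\ref{lem:guard} in \S\ref{sec:oddguard}.

\subsection{Proving Lemma~\ref{lem:common}}\label{sec:common}

\begin{proof}[Proof of Lemma~\ref{lem:common}]
Suppose not. Let $B_0,\dots,B_k$ be the blocks, with $B_0$ belonging to $\beta$.
Let $e_i$ be the number, modulo~$2$, of $\beta$-edges or $\gamma$-edges with
both ends in $B_i$. The $e_i$ with even $i$ sum to $1$, and so do those with odd
$i$. Moreover,
\[
\sigma_i:=\sigma(r_i)\equiv e_0+\dots+e_{i-1}.
\]
Let $w^*$ be the heavier of $w(\beta)$ and $w(\gamma)$. We make two
observations.

First, $\sigma_i=\sigma_j$ whenever $j\ge i+2$. Otherwise both $r_{i+1}$ and an
edge inside a block lie between $r_i$ and $r_j$. These two routes are then
anticomplete, contradicting O1.

Second, if $k$ is odd, $1<i<k$, and $\sigma_i=1$, then $r_i$ is usable. Indeed,
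on each side of $r_i$ there is both another route and an edge inside a block.

Case 1: $k=2$. Then $e_1=1$, so $\sigma_1\ne\sigma_2$. But the span of $\gamma$
has length at least two and separates $r_1$ from $r_2$. This contradicts O1.

Case 2: $k\ge4$. By the first observation all $\sigma_i$ are equal, so
$e_1=\dots=e_{k-1}=0$. It follows that $k$ is odd and $e_0=e_k=1$. Hence $k\ge5$
and all $\sigma_i$ equal $1$. The routes $r_2$ and $r_4$ are usable and
disjoint. One of them misses $w^*$, contradicting O2.

Case 3: $k=3$. From $\sigma_1=\sigma_3$ we get $e_1=e_2$. Hence
$\sigma_2\equiv e_0+e_2\equiv1$, and $r_2$ is usable. By O2,
\[
w^*\in r_2\subseteq P[f(\gamma),\ell(\beta)].
\]
If $f(\gamma)<w^*<\ell(\beta)$, then $w^*=w(\beta)=w(\gamma)$. This gives
$\sigma_2\equiv\alpha(\beta)+\alpha(\gamma)\equiv0$, a contradiction.

Reversing $P$ changes both values of $\alpha$, so we may assume by symmetry that
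$w^*=f(\gamma)$. Then $B_1=\{w^*\}$ and $w^*=w(\beta)$. Thus $e_1=e_2=0$,
$e_0=e_3=1$, and $\alpha(\beta)=1$. The route $r_3$ misses $w^*$ and has
$\sigma_3=1$, so by O2 it is not usable. This forces
$B_3=\{\ell(\gamma)-1,\ell(\gamma)\}$. The only $\gamma$-edge is then the last
edge of the span of $\gamma$. Hence $\alpha(\gamma)=0$, a contradiction.
\end{proof}

\subsection{Proving Lemma~\ref{lem:guard} for odd holes}\label{sec:oddguard}

For a major vertex $x$, equation~\eqref{eq:oddlen} shows that every attachment
$p$ satisfies $p\equiv f(x)+\varphi_x(p)$. In particular $\ell(x)\equiv f(x)+1$.
If $x$ and $y$ are nonadjacent major vertices with $f(x)\equiv f(y)$, then each
of their routes $r$ satisfies
\begin{equation}\label{eq:sigma}
\|r\|\equiv\sigma(r).
\end{equation}
Call $x$ and $y$ \emph{evenly joined} if all their routes have even length.

\begin{lemma}\label{lem:helly}
Let $v\in V(P)$, $x\in M$, and $Y\subseteq M\setminus N[x]$. Suppose that $f$
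has constant parity on $Y\cup\{x\}$, and that any two nonadjacent members of
$Y\cup\{x\}$ are evenly joined. Then some vertex of $P-v$ is adjacent to every
vertex of $Y$.
\end{lemma}

We deduce Lemma~\ref{lem:guard} first and prove Lemma~\ref{lem:helly}
afterwards.

\begin{proof}[Proof of Lemma~\ref{lem:guard} for odd $C$]
Partition $M$ into seven classes. The first consists of the vertices adjacent to
$v-1$ or $v+1$. The remaining neighbors of $v$ form two classes, according to
the parity of $f$. All other vertices form four classes, according to $\alpha$
and the parity of $f$.

For $x\in M$, let $Y$ consist of the vertices outside $N[x]$ in the class of
$x$. We find a set $K(x)\subseteq V(P)\setminus\{v\}$ of at most ten vertices
with $Y\subseteq N[K(x)]$. This suffices, because for
$K(x_1,\dots,x_j)=K(x_j)$ a surviving sequence has at most one member in each
class.

For the first class, take $v-1$ and $v+1$. In the next two classes, any
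nonadjacent pair has the route $\{v\}$, which is anticomplete to all its other
routes. The pair is evenly joined by O1 and~\eqref{eq:sigma}, so
Lemma~\ref{lem:helly} applies.

Now let $x$ lie in one of the last four classes. By Lemma~\ref{lem:common}, any
two nonadjacent members of this class have a common attachment. Let $Y_1$
consist of the vertices of $Y$ adjacent to neither $f(x)$ nor $\ell(x)$. Each of
them has a common attachment with $x$ in the interior of the span of $x$. Hence
\[
u=\min\bigl(\{\ell(x)-1\}\cup\{\ell(y):y\in Y_1\}\bigr)
\]
satisfies $f(x)<u<\ell(x)$.

We claim that $f(y)\le u+1$ for each $y\in Y_1$. This is clear if
$u=\ell(x)-1$. Otherwise $u=\ell(y')$ for some $y'\in Y_1$. If $f(y)\ge u+2$,
then $y$ and $y'$ have no common attachment, so they are adjacent. Let $c$ be a
common attachment of $x$ and $y$, and $c'$ one of $x$ and $y'$. Then
$x\,c\,y\,y'c'$ is a hole of length five, contradicting F1.

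Let $p$ and $q$ be the attachments of $x$ nearest to $u$ with $p<u<q$. Let $Y_2$
consist of the vertices of $Y_1$ with no neighbor among
\[
u,\quad u+1,\quad p-1,\quad p,\quad q,\quad q+1.
\]
Every member of $Y_2\cup\{x\}$ has attachments on both sides of $u$. Consider
two nonadjacent members. They have a common attachment $c\ne u$, which is an
even route. They also have a route on each side of $u$, and routes on opposite
sides are anticomplete. By O1 and~\eqref{eq:sigma}, all their routes that avoid
$u$ are even. Let $r$ be a route containing $u$.
\begin{itemize}
\item If one of the two members is $x$, then $r\subseteq P[p,q]$. By the
definition of $Y_2$, the vertex $c$ lies outside $P[p-1,q+1]$. So $r$ is
anticomplete to $c$, and $r$ is even.
\item If the members are $y,y'\in Y_2$ with $\varphi_y(u)=\varphi_{y'}(u)$, then
$\sigma(r)=0$, and $r$ is even.
\end{itemize}
Split $Y_2$ in two according to $\varphi_y(u)$, and apply Lemma~\ref{lem:helly}
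to each part. Let $K(x)$ consist of the two resulting vertices, $f(x)$,
$\ell(x)$, and the six vertices displayed above. We omit $v$ if it occurs, as it
has no neighbor in $Y$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:helly}]
Let $E_y$ be the set of $y$-edges. We first show that
$|\bigcap_{y\in X}E_y|$ is odd for every nonempty stable set
$X\subseteq Y\cup\{x\}$. The span of $X$ has odd length, by the assumption on
$f$. Cut it at all attachments of $X$. Each piece is an edge in some $E_y$, or
forms a hole with a member of $X$, or is a route for two members of $X$. Pieces
of the last two kinds are even, so $|\bigcup_{y\in X}E_y|$ is odd. By
inclusion--exclusion,
\[
1\equiv\sum_{\varnothing\ne X'\subseteq X}\Bigl|\bigcap_{y\in X'}E_y\Bigr|.
\]
By induction on $|X|$, the $2^{|X|}-2$ terms with $X'\ne X$ are odd. So the term
with $X'=X$ is odd.

For $y\in Y$, let $S(y)$ be the set of common attachments $c$ of $x$ and $y$
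with $c\not\equiv v$. If $y,y'\in Y$ are adjacent, then one of $S(y)$ and
$S(y')$ contains the other. Otherwise choose $c\in S(y)\setminus S(y')$ and
$c'\in S(y')\setminus S(y)$. They are nonadjacent since $c\equiv c'$, so
$x\,c\,y\,y'c'$ is a hole of length five.

For each inclusion-minimal set among the $S(y)$, choose one vertex $y$ giving
that set. The chosen vertices and $x$ form a stable set. By the first paragraph,
both ends of some edge of $P$ are adjacent to all of them. The end $c$ with
$c\not\equiv v$ belongs to every minimal set, and hence to every $S(y)$.
\end{proof}

\section{Even holes}\label{sec:even}

This section proves Lemmas~\ref{lem:few} and~\ref{lem:guard} when $C$ is even.
By F1, all holes of $H$ are odd.

Consecutive attachments $p<q$ of a bridge $\beta$ now satisfy
$\|\beta(p,q)\|\equiv q-p+1$, whether $\beta(p,q)\cup P[p,q]$ is a triangle or a
hole. In particular, consecutive attachments of a major vertex are at odd
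distance. Let $\iota_\beta(p)$ be the number of attachments of $\beta$ in
$P[0,p]$. By additivity, any distinct attachments $p$ and $q$ satisfy
\begin{equation}\label{eq:evenlen}
\|\beta(p,q)\|\equiv p+q+\iota_\beta(p)+\iota_\beta(q).
\end{equation}
By~\eqref{eq:flip}, every bridge has an even number of attachments.

Let $r$ be a route whose ends $p$ and $q$ are attached to $\beta$ and $\gamma$,
respectively. In this section, let $\sigma(r)$ be
$\iota_\beta(p)+\iota_\gamma(q)$ modulo~$2$. By~\eqref{eq:evenlen}, the hole
formed by anticomplete routes $r$ and $r'$ has parity $\sigma(r)+\sigma(r')$.
Therefore:
\begin{itemize}
\item[E:] Anticomplete routes have different values of $\sigma$. In particular,
no three routes for the same two bridges are pairwise anticomplete.
\end{itemize}

\subsection{Proving Lemma~\ref{lem:few} for even holes}

\begin{proof}[Proof of Lemma~\ref{lem:few} for even $C$]
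Consider two bridges that are anticomplete and apart, and let $n_i=|B_i|$ for
their blocks. Nonconsecutive routes are anticomplete, so $k\le4$ by E. For
$0<i<k$ we have
\[
\sigma(r_{i+1})\equiv\sigma(r_i)+n_i.
\]
If such an $n_i$ is even, then $r_i$ and $r_{i+1}$ are not anticomplete, by E.
In that case $B_i$ consists of two adjacent vertices, and we call it a
\emph{cap}.

If $k=2$, then $n_1$ is even. So all attachments of one bridge form a cap, which
is impossible for a shortcut. If $k\ge3$, then $n_1+n_2$ is odd by E. If $k=4$,
then $n_2+n_3$ and $n_1+n_2+n_3$ are odd as well. So the pair has one of three
types.
\begin{enumerate}
\item $k=3$, $n_1$ is odd, and $B_2$ is a cap.
\item $k=3$, $n_2$ is odd, and $B_1$ is a cap.
\item $k=4$, $n_2$ is odd, and $B_1$ and $B_3$ are caps.
\end{enumerate}
Every $3$-coloring of the edges of $K_{17}$ has a monochromatic triangle. So it
suffices to exclude bridges $\beta_1,\beta_2,\beta_3$ with
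$f(\beta_1)<f(\beta_2)<f(\beta_3)$ whose three pairs have the same type.

For type~3, the pair $(\beta_1,\beta_2)$ shows that the attachments of $\beta_2$
form two caps. Blocks never split a cap. So $n_2$ is even for the pair
$(\beta_2,\beta_3)$, a contradiction.

For type~1, the last two attachments of each of $\beta_1$ and $\beta_2$ form a
cap. By the pair $(\beta_2,\beta_3)$, all other attachments of $\beta_2$ precede
$f(\beta_3)$. By the pair $(\beta_1,\beta_3)$, the vertex $f(\beta_3)$ precedes
the cap of $\beta_1$. By the pair $(\beta_1,\beta_2)$, the cap of $\beta_2$
follows that of $\beta_1$. So the block $B_1$ of $(\beta_1,\beta_2)$ contains
all but two attachments of $\beta_2$. Then $n_1$ is even, a contradiction.

Type~2 becomes type~1 when $P$ is reversed.
\end{proof}

\subsection{Proving Lemma~\ref{lem:guard} for even holes}

\begin{proof}[Proof of Lemma~\ref{lem:guard} for even $C$]
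Let $K(x_1,\dots,x_j)$ consist of $v-1$, $v+1$, and all vertices other than $v$
on subpaths of length at most three that contain attachments of two of
$x_1,\dots,x_j$. Each such subpath contains a route of length at most three. Two
nonadjacent major vertices have at most ten such routes, since otherwise the
first, sixth, and eleventh would contradict E. Hence a surviving sequence of
length $j$ is mapped to $O(j^2)$ vertices. It remains to bound $j$.

Take a surviving sequence and discard its first member. The remaining members
are pairwise nonadjacent and have no neighbor in $\{v-1,v+1\}$. Moreover,
\begin{quote}
$(\dagger)$ no subpath of $P-v$ of length at most three contains attachments of
three members,
\end{quote}
because the last of the three would not survive.

There are four kinds of members. A member may be nonadjacent to $v$. Otherwise
its other attachments lie on both sides of $v$, only on the left, or only on the
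right. Color a pair of members $0$ if it has a route of length zero other than
$\{v\}$. Otherwise color it $1$ if it has a route of length one, and $2$ if not.
No route of length one contains $v$. If the sequence is longer than a suitable
constant, Ramsey's theorem gives $17$ members of one kind whose pairs all have
one color $\lambda$.

Case 1: $\lambda\in\{0,1\}$. Arrange four of the members cyclically. For each
consecutive pair, choose a route of length $\lambda$ that avoids $v$. By
$(\dagger)$, these four routes are pairwise anticomplete, and each contains
attachments of only its own two members. Together with the four members they
form a hole of length $4(\lambda+2)$, contradicting F1.

Case 2: $\lambda=2$, and the members are nonadjacent to $v$. Then they are
pairwise apart, contradicting Lemma~\ref{lem:few}.

Case 3: $\lambda=2$, and the members are adjacent to $v$. For each pair, the
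route $\{v\}$ is anticomplete to every other route. So all other routes are odd
by F1, and no two of them are anticomplete by E. This excludes members with
attachments on both sides of $v$. By symmetry, assume that all attachments other
than $v$ lie on the left. Each member has an odd number of left attachments, so
these span a subpath of even length.

A pair of members has at most two routes left of $v$, since a first and a third
would be anticomplete. Suppose that it has two. Then all left attachments of one
member lie between two consecutive attachments of the other. The distance
between those two is the sum of two odd routes and an even span. It is therefore
even, which is impossible.

So the left attachments of the members span pairwise disjoint subpaths. Take
three members in left-to-right order. The left route for the outer two consists
of two odd routes and the even span of the middle member. It is even, a
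contradiction.
\end{proof}

\section{Concluding remarks}\label{sec:end}

We have shown that recognizing perfect graphs and detecting holes of either
parity are $\LOG$-complete. The running time of our algorithm is a polynomial of
large degree, so it does not compete with~\cite{CLL,LLT} in time. It would be
interesting to combine logarithmic space with a small exponent. The hole that we
output need not be a shortest one, and we leave open the space needed to find a
shortest hole of a given parity. Another natural question is whether the method
extends to signed graphs, which would place the recognition of balanced matrices
in $\LOG$.

\begin{thebibliography}{99}
\small
\bibitem{Bienstock} D. Bienstock. On the complexity of testing for odd holes and
induced odd paths. \emph{Discrete Math.} 90:85--92, 1991. Corrigendum,
102:109, 1992.
\bibitem{CL} H.-C. Chang and H.-I. Lu. A faster algorithm to recognize
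even-hole-free graphs. \emph{J. Combin. Theory Ser. B} 113:141--161, 2015.
\bibitem{CLL} Y.-C. Chiu, K.-Y. Lai, and H.-I. Lu. Improved algorithms for
recognizing perfect graphs and finding shortest odd and even holes.
arXiv:2207.07613, 2022.
\bibitem{CCLSV} M. Chudnovsky, G. Cornu\'ejols, X. Liu, P. Seymour, and
K. Vu\v{s}kovi\'c. Recognizing Berge graphs. \emph{Combinatorica} 25:143--186,
2005.
\bibitem{CKS} M. Chudnovsky, K. Kawarabayashi, and P. Seymour. Detecting even
holes. \emph{J. Graph Theory} 48:85--111, 2005.
\bibitem{CRST} M. Chudnovsky, N. Robertson, P. Seymour, and R. Thomas. The
strong perfect graph theorem. \emph{Ann. of Math.} 164:51--229, 2006.
\bibitem{CSSS} M. Chudnovsky, A. Scott, P. Seymour, and S. Spirkl. Detecting an
odd hole. \emph{J. ACM} 67(1), 2020. arXiv:1903.00208.
\bibitem{CCKV} M. Conforti, G. Cornu\'ejols, A. Kapoor, and K. Vu\v{s}kovi\'c.
Even-hole-free graphs, Part II: Recognition algorithm. \emph{J. Graph Theory}
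40:238--266, 2002.
\bibitem{CR} M. Conforti and M. R. Rao. Testing balancedness and perfection of
linear matrices. \emph{Math. Programming} 61:1--18, 1993.
\bibitem{CM} S. A. Cook and P. McKenzie. Problems complete for deterministic
logarithmic space. \emph{J. Algorithms} 8:385--394, 1987.
\bibitem{KKLV} J. K\"obler, S. Kuhnert, B. Laubner, and O. Verbitsky. Interval
graphs: Canonical representations in logspace. \emph{SIAM J. Comput.}
40:1292--1315, 2011.
\bibitem{LLT} K.-Y. Lai, H.-I. Lu, and M. Thorup. Three-in-a-tree in near linear
time. In \emph{Proc. STOC}, 2020. arXiv:1909.07446.
\bibitem{Reif} J. H. Reif. Symmetric complementation. \emph{J. ACM}
31:401--421, 1984.
\bibitem{Reingold} O. Reingold. Undirected connectivity in log-space.
\emph{J. ACM} 55(4), 2008.
\bibitem{Tantau} T. Tantau. Logspace optimization problems and their
approximability properties. \emph{Theory Comput. Syst.} 41:327--350, 2007.
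\end{thebibliography}
\end{document}
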